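\documentclass[11pt]{amsart}
\usepackage[vmargin=1in,hmargin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fii}{\mathfrak i}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
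\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\title[Torelli groups are not K\"ahler]{Johnson homomorphisms, cup products, and the K\"ahler problem for Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Torelli group of a surface of genus $g\geq 4$ is not the fundamental group of a compact K\"ahler manifold or of a normal projective variety. Together with known results in genus $2$ and $3$, this settles the K\"ahler problem for Torelli groups. Using the representation theory of the symplectic group, we determine the infinitesimal symmetries of the kernel of the cup product on first cohomology, and we find that none of them defines a Hodge decomposition. We also use abelian cycles and higher Johnson homomorphisms to show that the Johnson kernel and the deeper terms of the Johnson filtration are not $1$-formal. No finite-index subgroup of these terms is K\"ahler.
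\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Torelli group and the Johnson filtration}
Write $\Sigma_{g,p}^b$ for a closed oriented genus $g$ surface carrying $p$ marked points and $b$ embedded disks, where $p+b\leq 1$ throughout. Its mapping class group $\Mod_{g,p}^b$ acts on $H_{\Z}:=H_1(\Sigma_g;\Z)$, and the Torelli group $\I_{g,p}^b$ is defined by the exact sequence
\[1\to \I_{g,p}^b\to \Mod_{g,p}^b\to \Sp_{2g}(\Z)\to 1.\]
Replacing $H_{\Z}$ by the nilpotent quotients of the fundamental group gives the Johnson filtration $\I_{g,p}^b=\I_{g,p}^b(1)\supset \I_{g,p}^b(2)\supset\cdots$, whose second term is the Johnson kernel $\K_{g,p}^b$. For $g\geq 3$, Johnson proved that $\I_{g,p}^b$ is finitely generated \cite{JohnsonI} and that his homomorphism $\tau$ computes its rational abelianization \cite{JohnsonHomom,JohnsonIII}. Hain \cite{Hain} used $\tau$ to find the kernel of the cup product on $H^1(\I_g;\Q)$.

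\subsection{K\"ahler groups}
A group is \emph{K\"ahler} if it is the fundamental group of a compact K\"ahler manifold. Farb \cite{Farb} raised the K\"ahler problem for mapping class groups, and Dimca--Papadima \cite{DP} and Hain \cite{Hain3} studied it for Torelli groups. The group $\I_2$ is not finitely generated \cite{MM}, so it is not K\"ahler. Hain \cite{Hain3} proved that the genus $3$ Torelli groups are not K\"ahler, because their Malcev Lie algebras have no quadratic presentation.

For $g\geq 4$ the problem was left open, and $\I_g$ passes the usual tests. Its first Betti number is even, and its Malcev Lie algebra is quadratically presented \cite{Hain,Hain3}. Dimca--Papadima \cite{DP} showed that $\K_g$ must be finitely generated if $\I_g$ is K\"ahler, but $\K_g$ turned out to be finitely generated \cite{EH,CEP}. Gaifullin \cite{Gaifullin} recently proved that $H_2(\I_g;\Z)$ is finitely generated as well.

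\subsection{Results for $\boldsymbol{\I_{g,p}^b}$}
Our first theorem handles all of the remaining genera.

\begin{maintheorem}\label{theorem:kahler}
For $g\geq 4$, the group $\I_{g,p}^b$ is not the fundamental group of a compact K\"ahler manifold or of a normal complex projective variety. The same holds for every finite-index subgroup of $\I_{g,p}^b$ with the same first Betti number.
\end{maintheorem}

By a theorem of Putman \cite[Theorem B]{Putman}, the second statement covers every finite-index subgroup that contains the Johnson kernel.

The obstruction lies in the cup product. For a group $G$ with finite first Betti number, set
\[K(G):=\ker\big(\cup:\bw^2H^1(G;\C)\to H^2(G;\C)\big).\]
An endomorphism of $H_1(G;\C)$ acts on $\bw^2H^1(G;\C)$ as a derivation. We let $\fs(G)$ be the Lie algebra of endomorphisms that preserve $K(G)$. The next theorem says that the Torelli group has only the obvious ones.

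\begin{maintheorem}\label{theorem:symmetries}
For $g\geq 4$, we have $\fs(\I_g)=\fsp_{2g}(\C)\oplus\C\cdot\mathrm{id}$.
\end{maintheorem}

\subsection{Results for $\boldsymbol{\I_{g,p}^b(k)}$}
A finitely generated group is \emph{$1$-formal} if its Malcev Lie algebra is the degree completion of a graded Lie algebra with generators in degree $1$ and relations in degree $2$. K\"ahler groups are $1$-formal \cite{DGMS}. The group $\I_g$ is $1$-formal when $g\geq 4$, and we show that this fails further down the Johnson filtration. The proof also applies to the handlebody Torelli group $\mathcal{HI}_{g,p}^b$, which consists of the elements of $\I_{g,p}^b$ that extend over a fixed handlebody.

\begin{maintheorem}\label{theorem:formal}
Let $g\geq 4$ and $k\geq 2$. Let $\Gamma$ be $\I_{g,p}^b$ or $\mathcal{HI}_{g,p}^b$, and set $\Gamma(k):=\Gamma\cap\I_{g,p}^b(k)$. Then no finitely generated finite-index subgroup of $\Gamma(k)$ is $1$-formal. In particular, no finite-index subgroup of $\Gamma(k)$ is K\"ahler.
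\end{maintheorem}

Church--Ershov--Putman \cite{CEP} proved that $\I_g(k)$ is finitely generated when $g\geq\max(4,2k-1)$, so in that range finite generation gives no obstruction. Theorems \ref{theorem:kahler} and \ref{theorem:formal} have the following consequence.

\begin{corollary}\label{corollary:normal}
For $g\geq 4$, a K\"ahler normal subgroup of $\Mod_g$ that contains $\K_g$ has finite index in $\Mod_g$.
\end{corollary}

\subsection{Proof outline for Theorems \ref{theorem:kahler} and \ref{theorem:symmetries}}
We build on the method that Holden \cite{Holden} uses for handlebody Torelli groups, which goes back to Hain \cite{Hain}. That method pins down $K(G)$ from two sides. The bracket of Johnson homomorphisms produces elements of $K(G)$. Abelian cycles, moved around by a Lie algebra, produce homology classes that annihilate $K(G)$. The two are then compared on highest weight vectors.

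We make the same comparison in order to compute the symmetries of $K(G)$. A symmetry must send each of these homology classes to one that the bracket still kills. In Section \ref{section:upper}, we show that this rules out every highest weight vector of $\End(H_1(\I_g;\C))$ except those of $\fsp_{2g}(\C)\oplus\C$.

If $G$ is K\"ahler, then $K(G)$ is a Hodge substructure, and so $\fs(G)$ contains a nontrivial idempotent. This restriction on quadratic relations is classical; see Carlson--Toledo \cite{CT}. In Section \ref{section:kahler}, we check that the algebra in Theorem \ref{theorem:symmetries} has no such idempotent. We then use one more family of abelian cycles to reduce the cases $p+b=1$ to the closed case.

\subsection{Proof outline for Theorem \ref{theorem:formal}}
Let $N$ have finite index in $\Gamma(k)$. We start with an abelian cycle in $N$ and translate it by an element of the Torelli group. This produces $f,f'\in N$ whose commutator lies in the third term of the lower central series of $N$. In Section \ref{section:setupk}, we show that $1$-formality would force $\tau_{4k-2}([f,f'])$ to vanish. In Section \ref{section:nonformal}, we construct $f$ and $f'$ and compute that it does not.

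\subsection{Other groups}
We do not decide whether $\Mod_g$ is K\"ahler for $g\geq 4$, or whether $\I_g$ is the fundamental group of a noncompact smooth variety (see Remark \ref{remark:quasi}). Theorem \ref{theorem:kahler} also omits finite-index subgroups of $\I_{g,p}^b$ with larger first Betti number, if there are any. The harmonic map theory of Daskalopoulos--Mese \cite{DM} offers an analytic approach to homomorphisms from K\"ahler groups to mapping class groups. We do not use it.

\section{Preliminaries}

\subsection{Conventions}
Fix a symplectic basis $a_1,b_1,\dots,a_g,b_g$ of $H_{\Z}$ with $\omega(a_i,b_i)=1$, and let $H:=H_{\Z}\otimes\C$. We also write $\omega$ for $\sum_i a_i\wedge b_i$. The basis is represented by curves $\alpha_i,\beta_i$ lying in disjoint one-holed tori $P_i$, and the curves $\beta_i$ bound disks in our handlebody. Our commutator is $[x,y]=xyx^{-1}y^{-1}$, and $\gamma_jG$ is the $j$th term of the lower central series of $G$.

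\subsection{Cup products and abelian cycles}
Let $R(G)$ be the image of $H_2(G;\C)\to\bw^2H_1(G;\C)$. This map is dual to the cup product, so $R(G)$ is the annihilator of $K(G)$. Hence $\varphi\in\fs(G)$ if and only if $\varphi$ preserves $R(G)$. Commuting elements $x,y\in G$ define a homomorphism $\Z^2\to G$, and the resulting \emph{abelian cycle} shows that $[x]\wedge[y]\in R(G)$.

If $G'\subset G$ has finite index, then restriction is injective on cohomology with $\C$ coefficients. If moreover $G'$ and $G$ have the same first Betti number, then $K(G')=K(G)$ and $\fs(G')=\fs(G)$.

\subsection{Hodge theory}
We need only one consequence of Hodge theory for Theorem \ref{theorem:kahler}.

\begin{lemma}\label{lemma:hodge}
Let $X$ be a compact K\"ahler manifold or a normal projective variety, and let $G=\pi_1(X)$. Then $\fs(G)$ contains an idempotent $e$ whose complex conjugate is $\mathrm{id}-e$.
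\end{lemma}

\begin{proof}
We have $H^1(G)=H^1(X)$, and $H^2(G)$ injects into $H^2(X)$. So $K(G)$ is the kernel of the cup product of $X$. The group $H^1(X)$ carries a pure Hodge structure of weight $1$. In the normal case this holds because $H^1(X)$ injects into $H^1$ of a resolution. The cup product is a morphism of mixed Hodge structures \cite{Deligne}, so $K(G)$ is the sum of its components of types $(2,0)$, $(1,1)$ and $(0,2)$. The projection of $H^1(X;\C)$ onto $H^{1,0}$ acts on these components by $2$, $1$ and $0$. Take $e$ to be its transpose.
\end{proof}

\section{The Johnson homomorphisms}

\subsection{The first Johnson homomorphism}
Set $V:=\bw^3H/(H\wedge\omega)$. For $g\geq 3$, the map $\tau$ gives $\Sp_{2g}(\Z)$-equivariant isomorphisms \cite{JohnsonHomom,JohnsonIII}
\[H_1(\I_{g,p}^b;\C)\cong\begin{cases}V&(p=b=0)\\ \bw^3H&(p+b=1).\end{cases}\]
The image of $\tau$ spans $\bw^3H$ also when $g=2$ and $b=1$. Since $\Sp_{2g}(\Z)$ is Zariski dense in $\Sp_{2g}(\C)$, the space $R(\I_{g,p}^b)$ is invariant under $\Sp_{2g}(\C)$ and its Lie algebra.

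\subsection{Higher Johnson homomorphisms}\label{subsection:higher}
The group $\I_g^1(j)$ consists of the mapping classes acting trivially on $F/\gamma_{j+1}F$, where $F$ is the fundamental group of the complement of the disk. The groups $\I_{g,1}(j)$ and $\I_g(j)$ are defined by the action and the outer action on $\pi/\gamma_{j+1}\pi$, where $\pi=\pi_1(\Sigma_g)$. These filtrations satisfy $[\I(i),\I(j)]\subset\I(i+j)$, and the maps $\I_g^1\to\I_{g,1}\to\I_g$ respect them.

Let $L$ be the free Lie algebra on $H$. The $j$th Johnson homomorphism $\tau_j$ sends $\I_g^1(j)$ to the derivations of $L$ of degree $j$, and it takes commutators to brackets \cite{MoritaHigher}. Up to sign, it has the following values \cite{JohnsonHomom,MoritaCasson}.
\begin{itemize}
\item Suppose a bounding pair with homology class $e$ cuts off a genus $1$ subsurface that contains $P_i$ and misses the disk. Then $\tau_1$ of the bounding pair map is $a_i\wedge b_i\wedge e$, which acts by
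\[h\mapsto\omega(a_i,h)[b_i,e]+\omega(b_i,h)[e,a_i]+\omega(e,h)[a_i,b_i].\]
\item Suppose a one-holed torus missing the disk has homology with symplectic basis $a,b$. Then $\tau_2$ of its boundary twist acts as $\ad([a,b])$ on $a$ and $b$, and as zero on their orthogonal complement.
\end{itemize}

Let $\fp_g:=L/(\sum_i[a_i,b_i])$. For $g\geq 2$, the graded Lie ring of $\pi$ is torsion-free and has complexification $\fp_g$ \cite{Labute}, and its center is trivial \cite{Asada}. By Shirshov's Freiheitssatz \cite{Shirshov}, any proper subset of the generators $a_i,b_i$ generates a free Lie subalgebra of $\fp_g$.

\begin{lemma}\label{lemma:inner}
If $f\in\I_g^1(j)$ maps into $\I_g(j+1)$, then $\tau_j(f)$ induces an inner derivation of $\fp_g$.
\end{lemma}

\begin{proof}
The class $f$ acts on $\pi/\gamma_{j+2}\pi$ as conjugation by some $h$. This $h$ is central modulo $\gamma_{j+1}\pi$. Since the graded Lie ring has no center, $h\in\gamma_j\pi$. Then $\tau_j(f)$ induces the bracket with the class of $h$.
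\end{proof}

\section{Representation theory}\label{section:rep}

From here through Section \ref{section:kahler}, we assume $g\geq 4$.

\subsection{Weights}
Let $a_i$ and $b_i$ have weights $\epsilon_i$ and $-\epsilon_i$. For $i\neq j$, let $E_{ij}\in\fsp_{2g}(\C)$ send $a_j\mapsto a_i$ and $b_i\mapsto-b_j$, and let $Y_i$ send $b_i\mapsto a_i$. Both kill the other basis vectors. The elements $E_{i,i+1}$ and $Y_g$ generate the algebra $\fn^+$ of raising operators. A weight $\sum_i m_i\epsilon_i$ is dominant if $m_1\geq\dots\geq m_g\geq 0$. We write $\Gamma_{0,1}$ and $\Gamma_{0,2}$ for the irreducible modules with highest weights $\epsilon_1+\epsilon_2$ and $2\epsilon_1+2\epsilon_2$.

\subsection{The module $\boldsymbol{V}$}\label{subsection:V}
The formula $\langle x_1\wedge x_2\wedge x_3,\,y_1\wedge y_2\wedge y_3\rangle=\det\omega(x_i,y_j)$ defines a symplectic form on $\bw^3H$. We identify $V$ with the orthogonal complement of $H\wedge\omega$. It is irreducible, and it is spanned by the vectors $u\wedge v\wedge r$ with $u,v,r$ pairwise orthogonal. We call these \emph{isotropic triples}. The vector $b_1\wedge b_2\wedge b_3$ is a lowest weight vector. The weight vectors of $V$ come in two types.
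\begin{itemize}
\item Type 1: multiples of a wedge of three basis vectors with distinct indices. The weight is $\pm\epsilon_i\pm\epsilon_j\pm\epsilon_l$.
\item Type 2: vectors $e\wedge\sum_{j\neq i}c_j\,a_j\wedge b_j$ with $e\in\{a_i,b_i\}$ and $\sum_jc_j=0$. The weight is $\pm\epsilon_i$.
\end{itemize}
All of these weights occur. See \cite[Chapter 17]{FH}.

\section{Setup for $\I_g$}\label{section:setup}

In this section we describe $K(\I_g)$ by explicit $2$-forms and record what these forms detect.

\subsection{The forms $\boldsymbol{\kappa_{u,v}}$}
For $u,v\in H$ with $\omega(u,v)=0$, define $\iota_{u,v}:\bw^3H\to H$ by
\[\omega(\iota_{u,v}y,\,r)=\langle y,\,u\wedge v\wedge r\rangle\qquad(r\in H).\]
The vector $\iota_{u,v}y$ is orthogonal to $u$ and $v$. If $y\in\bw^3H'$ for a subspace $H'$, then $\iota_{u,v}y\in H'$. Define an alternating form on $\bw^3H$ by
\[\kappa_{u,v}(x,y):=\omega(\iota_{u,v}x,\,\iota_{u,v}y)=\langle x,\,u\wedge v\wedge\iota_{u,v}y\rangle.\]
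The vector $u\wedge v\wedge\iota_{u,v}y$ is an isotropic triple, so $\kappa_{u,v}(x,y)=0$ for $x\in H\wedge\omega$. Thus $\kappa_{u,v}\in\bw^2V^*$. These forms are components of the bracket of first Johnson homomorphisms.

\begin{theorem}[{Hain, \cite[Section 10]{Hain}}]\label{theorem:hain}
The module $\bw^2V^*$ is multiplicity-free, and $K(\I_g)$ is its submodule $\Gamma_{0,2}\oplus\C$.
\end{theorem}

See also the statement in \cite{Holden}. The form $\kappa_{a_1,a_2}$ is nonzero, is killed by $\fn^+$, and has weight $2\epsilon_1+2\epsilon_2$. Every nonzero $\kappa_{u,v}$ lies in its orbit. So $K(\I_g)$ is spanned by the forms $\kappa_{u,v}$ and $\langle\cdot,\cdot\rangle$.

\begin{lemma}\label{lemma:cycles}
Let $B\subset H$ be an isotropic subspace of dimension $3$. If $x\in\bw^3B$ and $y\in V\cap\bw^3B^\perp$, then $x\wedge y\in R(\I_g)$.
\end{lemma}

\begin{proof}
We have $\langle x,y\rangle=0$. Also $\iota_{u,v}x\in B$ and $\iota_{u,v}y\in B^\perp$, so $\kappa_{u,v}(x,y)=0$.
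\end{proof}

\subsection{Detecting vectors}
The next lemma is used in both the closed case and the decorated cases.

\begin{lemma}\label{lemma:detect}
Let $B\subset H$ be an isotropic subspace of dimension $1$ or $3$. Let $w\in\bw^3H$ satisfy
\[\kappa_{u,v}(w,y)=0\quad\text{for all }u\in B^\perp,\ v\in u^\perp,\ y\in V\cap\bw^3B^\perp.\]
\begin{enumerate}
\item If $\dim B=1$, then $w\in H\wedge\omega$.
\item If $\dim B=3$, then $\langle w,u\wedge v\wedge r\rangle=0$ for every isotropic triple with $u,r\in B^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi\subset B^\perp$ be an isotropic plane with $\Pi\not\subset B$ and $B\not\subset\Pi$. We claim that $w$ pairs to zero with $\bw^2\Pi\wedge v$ for every $v\in\Pi^\perp$.

Since $B\not\subset\Pi$, the space $\Pi^\perp$ is spanned by vectors outside $B^\perp$. So we may assume that there is $v'\in B$ with $\omega(v',v)\neq0$. Since $\Pi\not\subset B$, some $u'\in B^\perp$ is not orthogonal to $\Pi$. Choose a basis $u,r$ of $\Pi$ with $\omega(u',u)\neq0$ and $\omega(u',r)=0$. Then $y:=u'\wedge v'\wedge r$ is an isotropic triple in $\bw^3B^\perp$, and
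\[\iota_{u,v}y=\omega(u',u)\,\omega(v',v)\,r.\]
So $\kappa_{u,v}(w,y)$ is a nonzero multiple of $\langle w,u\wedge v\wedge r\rangle$, and the claim follows.

Suppose $\dim B=1$. Every isotropic $3$-dimensional subspace contains a plane $\Pi\subset B^\perp$ that does not contain $B$. By the claim, $w$ is orthogonal to $V$. This proves (1).

Suppose $\dim B=3$. The claim proves (2) unless $u,r\in B$. In that case, note that $\dim(B^\perp\cap v^\perp)\geq 2g-4>3$. Choose $u_0\in B^\perp\cap v^\perp$ outside $B$. The claim applies to both terms of
\[u\wedge v\wedge r=(u+u_0)\wedge v\wedge r-u_0\wedge v\wedge r.\qedhere\]
\end{proof}

\section{Upper bound on $\fs(\I_g)$}\label{section:upper}

The algebra $\fs(\I_g)$ contains $\fsp_{2g}(\C)\oplus\C$, so it is an $\fsp_{2g}(\C)$-submodule of $\End(V)$. Theorem \ref{theorem:symmetries} therefore follows from the next proposition.

\begin{proposition}\label{proposition:hwv}
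Every highest weight vector in $\fs(\I_g)$ is a multiple of $\mathrm{id}$ or of $Y_1$.
\end{proposition}

Lemma \ref{lemma:detect} will exclude all other possibilities but one, which we treat first. The traceless endomorphisms $A$ of $H$ with $\omega(Au,v)=\omega(u,Av)$ form a copy of $\Gamma_{0,1}$. Such an $A$ acts on $\bw^3H$ as a derivation. Let $\varphi_A\in\End(V)$ be this action followed by the orthogonal projection to $V$. The map $A\mapsto\varphi_A$ is equivariant.

\begin{lemma}\label{lemma:01}
Some $\varphi_A$ does not lie in $\fs(\I_g)$.
\end{lemma}

\begin{proof}
Let $A$ act by $1$ on $a_1,b_1$, by $-1$ on $a_2,b_2$, and by $0$ on the other basis vectors. For $i=1,2$, set
\[\xi_i:=[a_i\wedge a_3\wedge a_4]\wedge[b_i\wedge a_3\wedge a_4]\in\bw^2V.\]
By Lemma \ref{lemma:cycles}, the vector $[a_1\wedge a_3\wedge a_4]\wedge[b_2\wedge a_3\wedge a_4]$ lies in $R(\I_g)$. Applying $E_{21}$ shows that $\xi_2-\xi_1\in R(\I_g)$. We have
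\[\varphi_A(\xi_2-\xi_1)=-2(\xi_1+\xi_2),\qquad\kappa_{b_3,b_4}(\xi_1)=\kappa_{b_3,b_4}(\xi_2)=1.\]
So $\varphi_A$ does not preserve $R(\I_g)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:hwv}]
Let $B:=\C\langle b_1,b_2,b_3\rangle$ and $x:=b_1\wedge b_2\wedge b_3$. A highest weight vector $\varphi\in\End(V)$ commutes with $\fn^+$, and $x$ generates $V$ under $\fn^+$. Hence $\varphi$ is determined by $w:=\varphi(x)$, and $w\neq0$. If $w$ has weight $\nu$, then $\varphi$ has weight
\[\mu=\nu+\epsilon_1+\epsilon_2+\epsilon_3,\]
and $\mu$ is dominant.

Now assume that $\varphi\in\fs(\I_g)$. For $y\in V\cap\bw^3B^\perp$, Lemma \ref{lemma:cycles} gives
\[w\wedge y+x\wedge\varphi(y)\in R(\I_g).\]
If $u\in B^\perp$, then $\iota_{u,v}x=0$, and so $\kappa_{u,v}(w,y)=0$. By Lemma \ref{lemma:detect}(2),
\begin{equation}\label{equation:vanish}
w\text{ pairs to zero with every isotropic triple having two factors in }B^\perp.
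\end{equation}
Note that $B^\perp$ contains every basis vector except $a_1,a_2,a_3$. We go through the weights $\nu$ listed in Section \ref{subsection:V}. For Type 2, dominance of $\mu$ leaves only $\epsilon_1$, $\epsilon_4$ and $-\epsilon_3$.

\medskip
$\boxed{\nu=\pm\epsilon_i\pm\epsilon_j\pm\epsilon_l}$: Here $w$ is a multiple of a monomial. Exchanging the letters $a$ and $b$ in this monomial gives an isotropic triple that pairs nontrivially with $w$. By \eqref{equation:vanish}, at least two factors of $w$ are among $b_1,b_2,b_3$. Fix two such factors, and let $m$ be the remaining index in $\{1,2,3\}$. Then $\mu$ is $0$, or $2\epsilon_m$, or $\epsilon_m\pm\epsilon_n$ for some $n\geq4$. The only dominant weights in this list are $0$ and $2\epsilon_1$. In these two cases $w$ is a multiple of $\mathrm{id}(x)$ and of $Y_1(x)$, respectively. Both $\mathrm{id}$ and $Y_1$ commute with $\fn^+$, so $\varphi$ is a multiple of one of them.

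\medskip
$\boxed{\nu=\epsilon_1\text{ or }\epsilon_4}$: Here $w=a_i\wedge\sum_{j\neq i}c_j\,a_j\wedge b_j$ with $i\in\{1,4\}$. For distinct $j,l\neq i$, the isotropic triple $b_i\wedge(a_j+a_l)\wedge(b_j-b_l)$ has its first and last factors in $B^\perp$. Its pairing with $w$ is $\pm(c_j-c_l)$. By \eqref{equation:vanish}, all the $c_j$ are equal. Their sum is zero, so $w=0$, a contradiction.

\medskip
$\boxed{\nu=-\epsilon_3}$: Here $\mu=\epsilon_1+\epsilon_2$ and $w=b_3\wedge\sum_{j\neq3}c_j\,a_j\wedge b_j$. For $j=1$ and for $4\leq j<g$, the operator $E_{j,j+1}$ kills $x$, and so it kills $w$. This gives $c_1=c_2$ and $c_4=\dots=c_g$. Together with $\sum_jc_j=0$, these equations determine $w$ up to scale. This argument applies to any highest weight vector of weight $\mu$ in $\End(V)$, so $\End(V)$ contains at most one copy of $\Gamma_{0,1}$. The map $A\mapsto\varphi_A$ is nonzero by Lemma \ref{lemma:01}, so its image is that copy. Thus $\fs(\I_g)$ contains every $\varphi_A$, which contradicts Lemma \ref{lemma:01}.
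\end{proof}

\section{The K\"ahler problem for $\I_{g,p}^b$}\label{section:kahler}

\subsection{The closed case}
Theorem \ref{theorem:symmetries} leaves no room for a Hodge decomposition.

\begin{proposition}\label{proposition:idempotent}
The only idempotents in $\fs(\I_g)$ are $0$ and $\mathrm{id}$.
\end{proposition}

\begin{proof}
By Theorem \ref{theorem:symmetries}, an idempotent has the form $X+c\cdot\mathrm{id}$ with $X\in\fsp_{2g}(\C)$. Then $X$ has at most two eigenvalues on $V$. Let $\pm\lambda_1,\dots,\pm\lambda_g$ be the eigenvalues of $X$ on $H$. By Section \ref{subsection:V}, its eigenvalues on $V$ are the numbers $\pm\lambda_i$ and $\pm\lambda_i\pm\lambda_j\pm\lambda_l$ with $i,j,l$ distinct.

Suppose some $\lambda_i$ is nonzero, say $\lambda_1$. Then the two eigenvalues are $\pm\lambda_1$, so $\lambda_2$ and $\lambda_3$ lie in $\{\pm\lambda_1\}$. But then $3\lambda_1$ is also an eigenvalue, a contradiction. So every $\lambda_i$ vanishes, and the idempotent has a single eigenvalue.
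\end{proof}

\subsection{The decorated cases}
Let $G$ be $\I_{g,1}$ or $\I_g^1$, so that $H_1(G;\C)=\bw^3H$.

\begin{proposition}\label{proposition:descend}
Every $\varphi\in\fs(G)$ preserves $H\wedge\omega$, and the induced endomorphism of $V$ lies in $\fs(\I_g)$.
\end{proposition}

The proof uses two lemmas about $R(G)$.

\begin{lemma}\label{lemma:onto}
The projection $\bw^3H\to V$ maps $R(G)$ onto $R(\I_g)$.
\end{lemma}

\begin{proof}
It is enough to show that $H^2(\I_g;\C)\to H^2(G;\C)$ is injective. The extension $1\to\pi\to\I_{g,1}\to\I_g\to1$ is a surface bundle whose Euler class $\chi$ is nonzero on the fiber. Multiplying by $\chi$ and integrating over the fiber gives injectivity for $\I_{g,1}$. By the Gysin sequence, the kernel of $H^2(\I_{g,1};\C)\to H^2(\I_g^1;\C)$ is spanned by $\chi$. Classes pulled back from $\I_g$ vanish on the fiber, so injectivity holds for $\I_g^1$ too.
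\end{proof}

\begin{lemma}\label{lemma:push}
For $h\in H$ and $y\in\bw^3(h^\perp)$, we have $(h\wedge\omega)\wedge y\in R(G)$.
\end{lemma}

\begin{proof}
By $\Sp_{2g}(\C)$-invariance, we may take $h=b_1$. Let $H':=\C\langle a_2,b_2,\dots,a_g,b_g\rangle$. Pushing the point or the disk around a simple loop of class $b_1$ gives a bounding pair map with Johnson image $\pm b_1\wedge\omega$. This map commutes with the Torelli group of a genus $g-1$ subsurface with homology $H'$. The resulting abelian cycles prove the lemma for $y\in\bw^3H'$.

It remains to treat $y=b_1\wedge e\wedge e'$, where $e,e'$ are basis vectors of $H'$. Choose a third basis vector $e''$ of $H'$. There is a root vector in $\fsp_{2g}(\C)$ that sends $e''$ to $b_1$ and kills $b_1$, $e$ and $e'$. Apply it to $(b_1\wedge\omega)\wedge(e''\wedge e\wedge e')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:descend}]
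Fix a nonzero $h\in H$ and let $w:=\varphi(h\wedge\omega)$. For $y\in\bw^3(h^\perp)$, Lemma \ref{lemma:push} gives
\[w\wedge y+(h\wedge\omega)\wedge\varphi(y)\in R(G).\]
Each $\kappa_{u,v}$ vanishes on $R(G)$ by Lemma \ref{lemma:onto}, and it vanishes on the second summand. So $\kappa_{u,v}(w,y)=0$. Lemma \ref{lemma:detect}(1) with $B=\C h$ shows that $w\in H\wedge\omega$. The induced endomorphism of $V$ preserves $R(\I_g)$ by Lemma \ref{lemma:onto}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:kahler}]
Let $G'$ be a finite-index subgroup of $\I_{g,p}^b$ with the same first Betti number, so that $\fs(G')=\fs(\I_{g,p}^b)$. Suppose $G'$ is the fundamental group of a compact K\"ahler manifold or a normal projective variety. Lemma \ref{lemma:hodge} gives an idempotent $e\in\fs(\I_{g,p}^b)$ with $\bar e=\mathrm{id}-e$. If $p+b=1$, then by Proposition \ref{proposition:descend} it induces an idempotent in $\fs(\I_g)$. The induced idempotent satisfies the same equation, since $H\wedge\omega$ is defined over $\Q$. Neither $0$ nor $\mathrm{id}$ satisfies this equation, which contradicts Proposition \ref{proposition:idempotent}.
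\end{proof}

\begin{remark}\label{remark:quasi}
Suppose $\I_g=\pi_1(X)$ for a smooth quasi-projective variety $X$. The Deligne splitting of $H^1(X;\C)$ has types $(1,0)$, $(0,1)$ and $(1,1)$, and it is compatible with the cup product. So the projection with kernel the $(0,1)$ part gives an idempotent in $\fs(\I_g)$. By Proposition \ref{proposition:idempotent} and Hodge symmetry, $H^1(X)$ has pure type $(1,1)$. Thus every smooth compactification of $X$ has first Betti number zero.
\end{remark}

\section{Setup for $\I_{g,p}^b(k)$}\label{section:setupk}

Let $g$, $k$ and $\Gamma$ be as in Theorem \ref{theorem:formal}, and let $N$ be a finitely generated finite-index subgroup of $\Gamma(k)$. This section reduces the theorem to finding suitable mapping classes.

\subsection{An obstruction to $\boldsymbol{1}$-formality}

\begin{proposition}\label{proposition:massey}
Suppose $f,f'\in N\cap\Gamma(2k-1)$ satisfy $[f,f']\in\gamma_3N$, and suppose $[f,f']$ has infinite order modulo $\Gamma(4k-1)$. Then $N$ is not $1$-formal.
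\end{proposition}

\begin{proof}
Assume that $N$ is $1$-formal. Its Malcev Lie algebra is then a product $\prod_{j\geq1}\mathfrak m_j$ of graded pieces, and the $i$th term of its closed lower central series is $\prod_{j\geq i}\mathfrak m_j$. Write
\[\log f=X+Y,\qquad\log f'=X'+Y',\]
with $X,X'\in\mathfrak m_1$ and $Y,Y'\in\prod_{j\geq2}\mathfrak m_j$. The degree $2$ component of $\log[f,f']$ is $[X,X']$. Since $[f,f']\in\gamma_3N$, we get $[X,X']=0$.

Let $\bar N$ be the image of $N$ in the nilpotent group $\Gamma/\Gamma(4k-1)$, and let $\rho$ be the induced map on Malcev Lie algebras. The Johnson filtration induces a filtration $F^\bullet$ of the Malcev Lie algebra of $\bar N$. It satisfies $[F^i,F^j]\subset F^{i+j}$, the term $F^k$ is the whole algebra, and $F^{4k-1}=0$. So $\rho Y,\rho Y'\in F^{2k}$. Since $f,f'\in\Gamma(2k-1)$, it follows that $\rho X,\rho X'\in F^{2k-1}$. Therefore
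\[\rho[\log f,\log f']=[\rho X,\rho Y']+[\rho Y,\rho X']+[\rho Y,\rho Y']\in F^{4k-1}=0.\]
Hence $f$ and $f'$ commute in the Malcev completion of $\bar N$. So $[f,f']$ has finite order in $\bar N$, a contradiction.
\end{proof}

\subsection{Translating an abelian cycle}
The next lemma supplies the relation needed in Proposition \ref{proposition:massey}.

\begin{lemma}\label{lemma:translate}
Let $c,s\in N$, and let $d,z\in\Gamma$ normalize $N$ and satisfy $[z,d]\in N$. Suppose that $z$ commutes with $c$, and that $s$ commutes with $c$ and $d$. Set $f:=[d,c]$ and $f':=[z,s]$. Then $[f,f']\in\gamma_3N$.
\end{lemma}

\begin{proof}
Write bars for classes in $H_1(N;\Z)$, on which $d$ and $z$ act by conjugation. These actions commute because $[z,d]\in N$. We have $\bar f=(d-1)\bar c$ and $z\bar c=\bar c$, so $z\bar f=\bar f$.

Since $f$ and $s$ commute, $[\bar f,\bar s]=0$ in $\gamma_2N/\gamma_3N$. Applying $z$ gives $[\bar f,z\bar s]=0$. Subtracting and using $\bar f'=(z-1)\bar s$, we get $[\bar f,\bar f']=0$.
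\end{proof}

\begin{lemma}\label{lemma:virtual}
There is a finite-index subgroup $\Gamma'\subset\Gamma$ that normalizes $N$ and satisfies $\Gamma'\cap\Gamma(k)\subset N$.
\end{lemma}

\begin{proof}
The group $\Gamma(k)$ is finitely generated, so it has only finitely many subgroups of each finite index. Thus $N$ has finitely many $\Gamma$-conjugates, and their intersection $N_0$ has finite index in $\Gamma(k)$. The quotient $\Gamma/\Gamma(k)$ embeds in the finitely generated nilpotent group $\I_{g,p}^b/\I_{g,p}^b(k)$. So $\Gamma/N_0$ is virtually polycyclic and has a torsion-free subgroup of finite index. This subgroup meets the finite group $\Gamma(k)/N_0$ trivially. Intersect its preimage in $\Gamma$ with the normalizer of $N$.
\end{proof}

\section{Non-formality of $\I_{g,p}^b(k)$}\label{section:nonformal}

\subsection{The mapping classes}
We work in $\I_g^1$ and use the same letters for the images in $\I_{g,p}^b$. All subsurfaces below miss the disk.

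Choose disjoint genus $2$ subsurfaces $S_{12}\supset P_1\cup P_2$ and $S_{34}\supset P_3\cup P_4$, each with one boundary component. Band sum $\beta_3$ with $\partial S_{12}$ along an arc that misses $P_4$. The new curve and $\beta_3$ bound a genus $2$ subsurface $S$ that contains $S_{12}$ and misses $P_4$. We use six mapping classes.
\begin{itemize}
\item The classes $y_1,y_2,y_3$ are the bounding pair maps given by $\alpha_2,\beta_2,\beta_3$ and their band sums with $\partial P_1$. We take the first two band sums inside $S_{12}$ and the third inside $S$.
\item The class $z$ is the bounding pair map given by $\alpha_3$ and its band sum with $\partial P_4$ inside $S_{34}$.
\item The class $t_0$ is the twist about $\partial P_4$.
\item Outside $S$, band sum $\beta_4$ with a parallel copy of $\beta_3$ along an arc that misses $\alpha_4$. The class $t_1$ is the twist about the boundary of a neighborhood of $\alpha_4$ and this curve. The neighborhood is a one-holed torus with homology basis $a_4,\,b_4+\delta b_3$, where $\delta=\pm1$.
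\end{itemize}
The four bounding pairs bound annuli in the handlebody, and the two separating curves bound disks. So all six classes lie in $\Gamma$. We replace each by a positive power that lies in the subgroup $\Gamma'$ of Lemma \ref{lemma:virtual}.

Define the iterated commutators
\[c:=[y_1,[y_1,\dots,[y_1,y_2]]],\quad d:=[y_1,[y_1,\dots,[y_1,y_3]]],\quad s:=[t_0,[t_0,\dots,[t_0,t_1]]],\]
with $k$, $k-1$ and $k-1$ entries, respectively. When $k=2$, this means $d=y_3$ and $s=t_1$. Set $f:=[d,c]$ and $f':=[z,s]$. Then
\[c\in\I_g^1(k),\qquad d\in\I_g^1(k-1),\qquad s\in\I_g^1(2k-2),\qquad f,f'\in\I_g^1(2k-1).\]

\begin{proposition}\label{proposition:noninner}
The derivation $\tau_{4k-2}([f,f'])$ induces a derivation of $\fp_g$ that is not inner.
\end{proposition}

Let $D:=\tau_{2k-1}(f)$ and $D':=\tau_{2k-1}(f')$, so that $\tau_{4k-2}([f,f'])=[D,D']$. Nonzero scalar factors do not affect the proposition, and we omit them below. Let $\fii\subset L$ be the ideal generated by $a_1$ and $b_1$. We compute $D$ and $D'$ separately.

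\subsection{The derivation $\boldsymbol{D}$}

\begin{lemma}\label{lemma:D}
We have $D(L)\subset\fii$ and $D(a_1)=-[\zeta,a_1]$, where
\[\zeta\equiv[\ad(a_2)^{k-2}b_3,\ \ad(a_2)^{k-1}b_2]\pmod{\fii}.\]
\end{lemma}

\begin{proof}
Consider derivations $D_1,D_2$ that take values in $\fii$ and satisfy $D_i(a_1)=-[\zeta_i,a_1]$ for some $\zeta_i\in L$. Their bracket takes values in $\fii$, and
\[[D_1,D_2](a_1)=-\big[\,[\zeta_1,\zeta_2]+D_1\zeta_2-D_2\zeta_1,\ a_1\big].\]
So the bracket is again of this form, with element congruent to $[\zeta_1,\zeta_2]$ modulo $\fii$. By Section \ref{subsection:higher}, the derivations $\tau_1(y_1)$, $\tau_1(y_2)$ and $\tau_1(y_3)$ are of this form, with elements $a_2$, $b_2$ and $b_3$. The lemma follows from the definition of $f$.
\end{proof}

\subsection{The derivation $\boldsymbol{D'}$}

\begin{lemma}\label{lemma:Dprime}
The derivation $D'$ kills $a_1,b_1,a_2,b_2$. The element $D'(b_3)$ is nonzero and lies in the subalgebra generated by $b_3,a_4,b_4$.
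\end{lemma}

\begin{proof}
Let $Z:=\tau_1(z)$ and $Q_i:=\tau_2(t_i)$, so that $D'=[Z,\ad(Q_0)^{k-2}Q_1]$. Set $\theta:=[a_4,b_4]$ and $\theta':=\theta+\delta[a_4,b_3]$. By Section \ref{subsection:higher}, all three derivations kill $a_1,b_1,a_2,b_2$, and:
\begin{itemize}
\item $Z(b_3)=\theta$;
\item $Q_0$ kills $b_3$ and acts as $\ad(\theta)$ on $a_4$ and $b_4$;
\item $Q_1$ kills $b_3$ and acts as $\ad(\theta')$ on $a_4$ and $b_4+\delta b_3$.
\end{itemize}
In particular, $Q_0\theta=0$ and $Q_1\theta'=0$. Hence
\[D'(b_3)=-Q_0^{k-2}Q_1\theta=\delta\,Q_0^{k-2}\big[[\theta',a_4],b_3\big].\]
This element involves only $b_3,a_4,b_4$. Its component of degree one in $b_3$ is $\delta\,[\ad(\theta)^{k-1}a_4,\,b_3]$, which is nonzero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:noninner}]
Since $D'$ kills $a_1$ and $b_1$, it preserves $\fii$. By Lemma \ref{lemma:D}, the derivation $[D,D']$ takes values in $\fii$, and $[D,D'](a_1)=[D'\zeta,a_1]$. The quotient of $\fp_g$ by the image of $\fii$ is the algebra $\fp_{g-1}$ on the generators $a_2,b_2,\dots,a_g,b_g$. We write bars for images in this quotient.

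Suppose $[D,D']$ induces $\ad(W)$ on $\fp_g$. Then $\overline W$ is central in $\fp_{g-1}$, so $\overline W=0$. Also $[W-D'\zeta,a_1]=0$ in $\fp_g$.

Let $U$ be the enveloping algebra of $\fp_{g-1}$, regarded as a module by left multiplication. There is a homomorphism $\fp_g\to U\rtimes\fp_{g-1}$ that sends $a_1$ to $1\in U$, sends $b_1$ to $0$, and fixes the other generators. For any $W'\in\fp_g$, it sends $[W',a_1]$ to $\overline{W'}\in U$. Since $\fp_{g-1}$ embeds in $U$, we conclude that $\overline{D'\zeta}=\overline W=0$.

On the other hand, Lemmas \ref{lemma:D} and \ref{lemma:Dprime} show that $\overline{D'\zeta}$ is the image of
\[\big[\ad(a_2)^{k-2}D'(b_3),\ \ad(a_2)^{k-1}b_2\big].\]
In a free Lie algebra, linearly independent elements never commute. The two entries of this bracket are therefore nonzero. They are independent because only the second involves $b_2$, so the bracket is nonzero in $L$. It does not involve $a_1$, $b_1$ or $a_3$, so by the Freiheitssatz it is nonzero in $\fp_{g-1}$. This is a contradiction.
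\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{theorem:formal}]
The elements $c$, $s$ and $[z,d]$ lie in $\Gamma'\cap\Gamma(k)\subset N$, and $d$ and $z$ normalize $N$. The class $c$ is supported in $S_{12}$ and $z$ is supported in $S_{34}$, so they commute. The classes $c$ and $d$ are supported in $S$ and $s$ is supported outside $S$, so $s$ commutes with both. By Lemma \ref{lemma:translate}, $[f,f']\in\gamma_3N$.

By Proposition \ref{proposition:noninner} and Lemma \ref{lemma:inner}, no nonzero power of $[f,f']$ maps into $\I_g(4k-1)$. So $[f,f']$ has infinite order modulo $\Gamma(4k-1)$, and Proposition \ref{proposition:massey} shows that $N$ is not $1$-formal. The last statement holds because K\"ahler groups are finitely generated and $1$-formal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:normal}]
Let $G$ be such a subgroup. Its image in $\Sp_{2g}(\Z)$ is central or has finite index \cite{BMS}. Since $V$ is irreducible, $\tau(G\cap\I_g)$ is zero or has finite index in $\tau(\I_g)$.

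Suppose the image of $G$ is central. Then $G\cap\I_g$ has index at most $2$ in $G$, so it is K\"ahler. It is either $\K_g$ or a finite-index subgroup of $\I_g$ containing $\K_g$. This contradicts Theorem \ref{theorem:formal} or Theorem \ref{theorem:kahler}.

So the image of $G$ has finite index. Then $\tau([G,\I_g])\neq0$, so $G\cap\I_g$ has finite index in $\I_g$. Hence $G$ has finite index in $\Mod_g$.
\end{proof}

\end{document}
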